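\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Bignorm}[1]{\Bigl\lVert#1\Bigr\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}
\newcommand{\N}{\mathbb N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\iK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A hereditarily indecomposable weak Hilbert space]
{A hereditarily indecomposable weak Hilbert space and its
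norm closed operator ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Calkin's theorem, the compact operators form the only proper
non-trivial closed ideal of $L(Z)$ for every infinite-dimensional
subspace $Z$ of a quotient of~$\ell_2$. We show that this property does
not characterize $\ell_2$, even among weak Hilbert spaces. We construct
a weak Hilbert space $X$ with a basis such that every operator from a
subspace of $X$ to a quotient of $X$ is a compact perturbation of a
multiple of the canonical map. In particular, a weak Hilbert space need
not contain an unconditional basic sequence.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the algebra $L(X)$ of operators on a Banach
space $X$ which is very close to a Hilbert space. Calkin \cite{Calkin}
proved that $L(\ell_2)$ has just one proper non-trivial closed ideal,
and Gohberg, Markus and Feldman \cite{GMF} extended this to $c_0$ and
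to $\ell_p$, $1\le p<\infty$. Sari, Schlumprecht, Tomczak-Jaegermann
and Troitsky \cite{SSTT} begin their study of $L(\ell_p\oplus\ell_q)$
with the problem of finding other such spaces and, more generally,
other spaces whose closed operator ideals can all be listed. The sums
$\ell_p\oplus\ell_q$, $1<p<q<\infty$, have since turned out to carry
$2^{\mathfrak c}$ closed ideals \cite{SZ,FSZ}. In the other direction,
Argyros and Haydon \cite{AH} constructed a predual of $\ell_1$ on which
every operator is a scalar multiple of the identity plus a compact
operator. A list of complete classifications is given in~\cite{KL}.

Hilbert space satisfies Calkin's theorem in a stronger, hereditary,
sense: the conclusion holds for each of its infinite-dimensional
\term{subquotients}, that is, quotients of subspaces. This leads us to
the weak Hilbert spaces of Pisier \cite{Pisier}, a class that is stable
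under taking subquotients and duals. A Banach space $X$ is a \term{weak
Hilbert space} if there are $C,\delta>0$ such that every
finite-dimensional subspace $E$ contains a subspace $F$, with $\dim
F\ge\delta\dim E$, which is $C$-isomorphic to a Hilbert space and
$C$-complemented in~$X$.

It is a long-standing question whether every infinite-dimensional weak
Hilbert space contains an unconditional basic sequence or whether, on
the contrary, such a space can be \term{hereditarily indecomposable}
(\term{HI}) in the sense of Gowers and Maurey \cite{GM}. This means that
no subspace is the direct sum of two infinite-dimensional subspaces.
Komorowski \cite{Kom} found weak Hilbert spaces without an unconditional
basis. Argyros, Beanland and Raikoftsalis \cite{ABR} constructed a weak
Hilbert space with an unconditional basis such that every operator on a
block subspace is diagonal plus strictly singular. On the HI side,
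Ferenczi constructed a uniformly convex example \cite{Fer97} and an
example all of whose infinite-dimensional quotients are HI \cite{Fer99},
and Deliyanni and Manoussakis \cite{DM} constructed asymptotic $\ell_2$
examples. One obstacle to combining these two lines of work is that the
weak Hilbert property is usually verified by $\ell_2$-estimates for
disjointly supported vectors, and such estimates force unconditionality.

Our main result is the following. It holds for real and for complex
scalars.

\begin{theorem}\label{main}
For every function $\Phi\colon\N\to\N$ there is a superreflexive Banach
space $X$ with a bimonotone basis $(e_i)_{i=1}^\infty$ and the following
properties.
\begin{enumerate}
\item\label{main-wH} $X$ is a weak Hilbert space. Moreover, for every
$n$, every subspace of $[e_i]_{i>n}$ of dimension at most $\Phi(n)$ is
$2$-isomorphic to a Hilbert space.
\item\label{main-op} Let $Y$ and $W$ be subspaces of $X$, and let
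$Q\colon X\to X/W$ be the quotient map. Then every operator from $Y$ to
$X/W$ has the form $\lambda Q_{|Y}+K$, where $\lambda$ is a scalar and
$K$ is compact.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{main-cor}
Every infinite-dimensional subquotient $Z$ of $X$ is an HI weak Hilbert
space, and so contains no unconditional basic sequence. The closed
ideals of $L(Z)$ are exactly
$$\{0\}\subsetneq\iK(Z)\subsetneq L(Z),$$
and $\iK(Z)$ has codimension one.
\end{corollary}

The case $W=\{0\}$ of (\ref{main-op}) is the ``multiple of the inclusion
plus compact'' property studied by Gowers \cite{Gow99} and Schlumprecht
\cite{Sch03}; see also \cite{AOST}. Argyros and Haydon \cite{AH} asked
about reflexive spaces with the scalar-plus-compact property, and
Argyros and Motakis \cite{AM} built a reflexive HI space on whose
subspaces all products of three strictly singular operators are compact.
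The point of Theorem~\ref{main} is that one can control all operators,
simultaneously for subspaces and for quotients, in a weak Hilbert space.

Here is the plan of the proof. The norm of $X$ is the $\ell_2$-sum of
seminorms $s_1,s_2,\dots$, and $s_l$ is defined in terms of
$s_{l+1},s_{l+2},\dots$. Thus every vector $x$ produces a measure
$(s_l(x)^2)_l$ on~$\N$. Section~\ref{sec:sets} provides a way of
telling such measures apart. It is a version of the solution of the
distortion problem by Odell and Schlumprecht \cite{OS}. In
Section~\ref{sec:space} we combine it with the coding method of Maurey
and Rosenthal \cite{MR} and of Gowers and Maurey \cite{GM} to
define~$X$. Norms given by an $\ell_2$-sum of implicitly defined terms
appear in \cite{Gow94}, interpolation was used to improve the geometry
of an HI space in \cite{Fer97}, and exponents tending rapidly to $2$
were used by Johnson~\cite{Johnson}.

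Each of our seminorms is allowed to change the norm only by a small
fixed factor. In Section~\ref{sec:wH} we show that, on vectors supported
after $n$, the first $n$ seminorms can be discarded, while the remaining
ones are almost Hilbertian in low dimensions. This proves
(\ref{main-wH}). In Section~\ref{sec:pairs} we show that the small
changes can nevertheless be accumulated without bound, along any pair
of asymptotically orthogonal weakly null sequences in $X$ and~$X^*$.
Section~\ref{sec:op} derives (\ref{main-op}) and the description of the
ideals.

\section{Notation and preliminaries}

Subspaces of Banach spaces are closed, and operators are bounded and
linear. We write $\iK(Z)$ for the compact operators on $Z$, and $[x_i]$
for the closed linear span of $(x_i)$. The space of finitely supported
scalar sequences is $c_{00}$, with unit vectors $(e_i)$. An element
$g\in c_{00}$ also acts as the functional $g(x)=\sum_ig(i)x(i)$.

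Intervals are intervals of $\N$, and $Ex$ is the restriction of $x$
to~$E$. Sets are \term{successive} if each lies to the left of the next,
and vectors are successive if their supports are. A \term{probability
vector} is a non-negative $u\in c_{00}$ with $\norm{u}_1=1$. Products,
minima $u\wedge v$, positive parts and inequalities of sequences are
understood coordinatewise. An \term{average} is an arithmetic mean.

We use two known results. The first is due to Pisier \cite{Pisier}; see
also \cite[Chapters~12 and~15]{PisierBook}.

\begin{theorem}\label{Pisier}
A Banach space $X$ is a weak Hilbert space if and only if there is $C$
such that $\abs{\det(x_i^*(x_j))_{i,j\le n}}\le C^n$ for all $n$ and all
$x_1,\dots,x_n\in B_X$, $x_1^*,\dots,x_n^*\in B_{X^*}$. Subspaces and
quotients of weak Hilbert spaces are weak Hilbert spaces, and every weak
Hilbert space has the approximation property.
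\end{theorem}

The second is the usual criterion for factorization through a Hilbert
space; see \cite[Theorem~9.13]{DJT} with exponent~$2$.

\begin{theorem}\label{criterion}
A Banach space $F$ is $C$-isomorphic to a Hilbert space provided that
$\sum_i\norm{y_i}^2\le C^2\sum_j\norm{x_j}^2$ for all finite families in
$F$ satisfying $\sum_i\abs{x^*(y_i)}^2\le\sum_j\abs{x^*(x_j)}^2$ for
every $x^*\in F^*$.
\end{theorem}

We also need a form of real interpolation (compare \cite{BL}) with exact
constants. Let $q$ and $b$ be seminorms on a vector space with $b\le
Mq$, where $M>0$, and let $\nu>0$. Put $\eta=\nu/(2+\nu)$,
$\kappa=\int_0^1(1-t)^2t^{\nu-1}\,dt$, and
\begin{equation}\label{Theta}
\begin{split}
d(\xi,t)&=\inf\{q(\xi-\zeta): b(\zeta)\le t\},\\
\Theta(\xi)&=\Bigl(\frac1\kappa\int_0^\infty
d(\xi,t)^2\,t^{\nu-1}\,dt\Bigr)^{1/(2+\nu)}.
\end{split}
\end{equation}

\begin{lemma}\label{interp}
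$\Theta$ is a seminorm and $M^{\eta-1}b\le\Theta\le q^{1-\eta}b^\eta$.
It increases with $q$ and $b$, and a linear map which is contractive for
$q$ and for $b$ is contractive for~$\Theta$.
\end{lemma}

\begin{proof}
If $b(\xi)=0$, then $d(\xi,\cdot)=0$. Otherwise
$$M^{-1}(b(\xi)-t)_+\le d(\xi,t)\le q(\xi)\bigl(1-t/b(\xi)\bigr)_+,$$
by the triangle inequality for $b$ on the left, and by taking $\zeta$ to
be a multiple of $\xi$ on the right. Integration gives the two bounds.
Since $d(\alpha\xi,t)=\abs\alpha d(\xi,t/\abs\alpha)$ for $\alpha\ne0$,
the function $\Theta$ is absolutely homogeneous. Since $d(\cdot,t)$ is
convex, so is the set $\{\Theta\le1\}$. Hence $\Theta$ is a seminorm.
The last two assertions hold for each $d(\cdot,t)$, and therefore
for~$\Theta$.
\end{proof}

\section{Almost disjoint sets of probability vectors}\label{sec:sets}

The methods of this section come from \cite{Sch91,GM,OS}. We give full
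proofs because we have to keep track of the lengths of the averages. For
$t\ge1$ put
$$\psi(t)=1+\log t,\qquad \varphi(t)=t/\psi(t),\qquad f(t)=18\psi(t).$$
Note that $\psi(t)\le t$, $\psi(st)\le\psi(s)\psi(t)$, and
$\psi(t^a)\le a\psi(t)$ for $a\ge1$.

\begin{proposition}\label{sets}
For all integers $K\ge2$ there are sets $\cV(K)$ and $\cU(K)$ of
probability vectors, and integers $R(K)\ge K$, with the following
properties.
\begin{enumerate}
\item\label{sets-V} Among any $R(K)$ successive probability vectors
there are $N\ge K$ whose average is in $\cV(K)$.
\item\label{sets-U} If $v_n\in\cV(K_n)$ are successive and
$K_n\to\infty$, then for every $N\ge2$ there are $N$ terms of $(v_n)$
whose average is in $\cU(N)$.
\item\label{sets-disj} If $u\in\cU(N)$, $u'\in\cU(M)$ and $\psi(M)\ge
N$, then $\norm{u\wedge u'}_1\le56\,\varphi(N)^{-1/2}$.
\end{enumerate}
\end{proposition}

The proof uses a variant of the norm of \cite{Sch91}. It is defined on
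real $c_{00}$ by
$$\norm\xi_S=\max\Bigl\{\norm\xi_\infty,\
\sup_{r\ge1}\frac{\norm\xi_{(r)}}{f(r)}\Bigr\},\qquad
\norm\xi_{(r)}=\max\sum_{a=1}^r\norm{E_a\xi}_S,$$
where the last maximum is over successive, possibly empty, intervals.
The norm is obtained by iterating this formula, starting with
$\norm\cdot_\infty$. It is $1$-unconditional, and
$\norm\xi_S\le\norm\xi_{(r)}\le\norm\xi_1$. In particular, the supremum
over $r$ is attained.

Call successive non-zero vectors $\xi_1,\dots,\xi_N$ \term{rapid} if
there are integers $N\le K_1<\dots<K_N$ with $\norm{\xi_i}_{(K_i)}\le1$
and $\sum_{h<i}\norm{\xi_h}_1\le\psi(K_i)$ for all~$i$.

\begin{lemma}\label{rapid}
If $\xi$ is the sum of $n$ consecutive terms of a rapid sequence, then
$\norm\xi_{(r)}\le19\psi(r)+n$ for every $r$, and
$\norm\xi_S\le2\varphi(n)$.
\end{lemma}

\begin{proof}
Each term with $K_i\ge r$ contributes at most $1$ to $\norm\xi_{(r)}$.
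The last term with $K_i<r$, if there is one, contributes at most $f(r)$,
and the terms before it have total $\ell_1$-norm at most $\psi(r)$. This
proves the first estimate.

For the second, observe that positive integers $n_1,\dots,n_h$ with sum
at most $n$ satisfy
\begin{equation}\label{phi}
\sum_{a=1}^h\varphi(n_a)\le6\psi(h)\varphi(n).
\end{equation}
Indeed, the terms with $n_a\ge\sqrt n$ add up to at most $2\varphi(n)$,
and the others to at most $\min\{n,h\sqrt n\}$. If $h\ge n^{1/4}$, then
$n\le4\psi(h)\varphi(n)$. If $h<n^{1/4}$, then $h\sqrt n\le
n^{3/4}\le4\varphi(n)$.

Now use induction on~$n$. The case $n=1$ and the case
$\norm\xi_S=\norm\xi_\infty$ are clear. So let
$\norm\xi_S=f(r)^{-1}\sum_{a\le r}\norm{E_a\xi}_S$. If $r\ge n$, the
first estimate gives $\norm\xi_S\le(19+\varphi(n))/18\le2\varphi(n)$.
Let $r<n$, so that $r\le K_i$ for all~$i$. For each $a$, group together
the terms supported in~$E_a$. No group contains all $n$ terms, since
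$f(r)>1$. At most $2r$ further terms meet some $E_a$, and each of them
contributes at most $\norm{\xi_i}_{(r)}\le1$. Regard each of these as a
group of its own. By the induction hypothesis and (\ref{phi}),
$$\sum_{a\le r}\norm{E_a\xi}_S\le12\psi(3r)\varphi(n)
\le2f(r)\varphi(n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sets}]
Let $\cV(K)$ consist of the probability vectors $v$ for which there are
$\xi,\xi^*\ge0$, with the same support as $v$, such that
\begin{equation}\label{VK}
\norm\xi_{(K)}\le1,\qquad\norm{\xi^*}_{S^*}\le2,\qquad
\norm{(v-\xi\xi^*)_+}_1\le1/K.
\end{equation}
Let $\cU(N)$ consist of the averages of successive vectors
$v_i\in\cV(K_i)$, $i\le N$, for which the pairs $(\xi_i,\xi_i^*)$ in
(\ref{VK}) can be chosen so that $(\xi_i)$ is rapid with the
integers~$K_i$. Then (\ref{sets-U}) follows by choosing the terms one
at a time.

To prove (\ref{sets-disj}), take $u\in\cU(N)$ and put $\xi=\sum\xi_i$
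and $\xi^*=\frac1N\sum\xi_i^*$. Then
$\norm{(u-\xi\xi^*)_+}_1\le\frac1N$, and
$\xi^*(y)\le\frac2N\norm y_{(N)}$ for all~$y$. Define $\zeta$ and
$\zeta^*$ from $u'$ in the same way. By Lemma~\ref{rapid},
$$\zeta^*(\xi)\le\frac2M\bigl(19\psi(M)+N\bigr)\le\frac{40}{\varphi(M)},
\qquad
\xi^*(\zeta)\le\frac{2f(N)}N\,2\varphi(M)=\frac{72\varphi(M)}{\varphi(N)}.$$
Since $\xi\xi^*\wedge\zeta\zeta^*\le(\xi\zeta^*)^{1/2}(\zeta\xi^*)^{1/2}$,
the Cauchy--Schwarz inequality gives
$$\norm{u\wedge u'}_1\le\tfrac2N+\bigl(2880/\varphi(N)\bigr)^{1/2}
\le56\,\varphi(N)^{-1/2}.$$

It remains to prove (\ref{sets-V}). For a probability vector $v$ let
$$H(v)=\max\Bigl\{\sum_{l\in\supp v}v(l)\log\xi(l):
\xi\ge0,\ \norm\xi_S\le1\Bigr\},$$
and let $\xi_v$ be a maximizer with the same support as~$v$. Define
$\xi_v^*=v/\xi_v$ on $\supp v$ and $\xi_v^*=0$ elsewhere.
Differentiating along the segment from $\xi_v$ to any $\xi\ge0$ in the
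unit ball gives $\xi_v^*(\xi)\le1$. Thus $\norm{\xi_v^*}_{S^*}\le1$.

Choose $h$ with $h^{-1}\log f(K^h)\le1/(2K^2)$, and put $R(K)=n=K^h$.
Let $u_1,\dots,u_n$ be probability vectors supported in successive
intervals $E_1,\dots,E_n$, and let $u$ be their average. By concavity of
the logarithm,
\begin{equation}\label{entropy}
H(u)\le\frac1n\sum_i\bigl(H(u_i)+\log\norm{E_i\xi_u}_S\bigr)
\le\frac1n\sum_iH(u_i)+\log\frac{f(n)}n.
\end{equation}
Place the $u_i$ in order at the leaves of a $K$-ary tree of height $h$,
and place at every other node the average $v$ of its children
$v_1,\dots,v_K$. Put
$$\Delta(v)=H(v)-\frac1K\sum_iH(v_i)+\log K.$$
The means of $\Delta$ over the $h$ generations have a telescoping sum,
which is at most $\log f(n)$ by (\ref{entropy}). So
$\Delta(v)\le1/(2K^2)$ at some node~$v$.

At this node put $\zeta=\frac1K\sum_i\xi_{v_i}$, and $\rho=\zeta/\xi_v$
on $\supp v$. Then $\sum v\log\rho=-\Delta(v)$ and $\sum
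v\rho=\xi_v^*(\zeta)\le1$. Since $\rho-1-\log\rho\ge\frac12(1-\rho)_+^2$,
we get
$$\norm{(v-\zeta\xi_v^*)_+}_1=\sum v\,(1-\rho)_+
\le\sqrt{2\Delta(v)}\le1/K.$$
Two families of $K$ successive intervals have fewer than $2K$
intersecting pairs, so $\norm\zeta_{(K)}\le2$. Hence $\zeta/2$ and
$2\xi_v^*$ satisfy (\ref{VK}), and $v\in\cV(K)$.
\end{proof}

\section{The space $X$}\label{sec:space}

Fix $\Phi$, and put $\tau=10^{-3}$, $m_0=1$ and $N_0=2$. We write
$R_k=R(N_k)$ and $\cU_k=\cU(N_k)$. For $l=1,2,\dots$ choose $\nu_l$,
$m_l$ and $N_l$, in this order, as follows.
\begin{itemize}
\item Take $0<\nu_l\le2^{-l-2}$ such that
$R_k^{2\nu_l}\le(1+\tau)^{2^{-l}}$ for $0\le k<l$. Put
$\eta_l=\nu_l/(2+\nu_l)$.
\item Take an integer $m_l>m_{l-1}$ such that
$c_l:=\frac14m_l^{-\eta_l/2}\le\tau2^{-l}$. Put
$\eps_l=l^{-2}m_l^{-6}$.
\item Take an integer $N_l\ge\max\{m_l^2,\Phi(l)^2+1\}$ such that
$\psi(N_l)\ge N_{l-1}$ and $56\,\varphi(N_l)^{-1/2}\le\eps_l$.
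\end{itemize}
With $\omega_k=\sum_{l>k}\nu_l$ we have
\begin{equation}\label{param}
\sum_lc_l\le\tau,\qquad\omega_k\le2^{-k-2},\qquad
R_k^{2\omega_k}\le1+\tau\qquad(k\ge0).
\end{equation}
By Proposition~\ref{sets}(\ref{sets-disj}),
\begin{equation}\label{disjoint}
\norm{u\wedge u'}_1\le\eps_n\quad\text{if }u\in\cU_k,\ u'\in\cU_{k'},\
k\ne k',\text{ and }k,k'\ge n.
\end{equation}

Call a vector of $c_{00}$ \term{algebraic} if its coordinates are
algebraic numbers. There are countably many tuples
$$(l,E_1,z_1,\dots,E_{i-1},z_{i-1},p),$$
where $l,i,p\in\N$, the $E$'s are finite intervals and the $z$'s are
algebraic vectors. Fix an injection $\sigma$ from these tuples into $\N$
such that $\sigma(l,\dots,p)\ge p$. A value $k=\sigma(l,\dots,p)$ is a
\term{code} with \term{level} $l$ and \term{start}~$p$.

A sequence $(E_i,z_i,u_i)_{i=1}^m$ is \term{$l$-special} if $m\le m_l$,
the $E_i$ are successive non-empty finite intervals in $(l,\infty)$, the
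vector $z_i$ is algebraic, both $z_i$ and $u_i$ are supported in $E_i$,
and
$$u_i\in\cU_{k_i},\quad\text{where}\quad
k_i=\sigma(l,E_1,z_1,\dots,E_{i-1},z_{i-1},\min E_i).$$

A \term{scale} is a sequence $s=(s_l)_{l\ge1}$ of seminorms on $c_{00}$
such that $s_l(Ex)\le s_l(x)$ for all intervals $E$, and $s_l(e_i)=0$
for $i<l$. From a scale $s$ we now build a new scale $\Gamma(s)$. It is
important for Lemma~\ref{head} that the interpolation takes place in a
space larger than~$c_{00}$.

Let $\cZ$ be the space of finitely non-zero sequences
$\xi=(\xi_h)_{h\ge1}$ of vectors in $c_{00}$, and write $E\xi=(E\xi_h)_h$.
For $x\in c_{00}$ define $\hat x\in\cZ$ by $\hat x_h=[h,\infty)x$. Then
$s_h(\hat x_h)=s_h(x)$ and $E\hat x=\widehat{Ex}$. For $l\in\N$ and a
probability vector $u$, define seminorms on $\cZ$ by
\begin{gather*}
q_l(\xi)=\Bigl(\sum_{h>l}s_h(\xi_h)^2\Bigr)^{1/2},\qquad
[\xi]_u=\sum_h\sqrt{u(h)}\,s_h(\xi_h),\\
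b_l(\xi)=\sup\sum_i\inf_\lambda\,[EE_i\xi-\lambda\hat z_i]_{u_i}.
\end{gather*}
The supremum is over all intervals $E$ and all $l$-special sequences
$(E_i,z_i,u_i)$, and $\lambda$ runs through the scalars. The $i$-th
summand is at most $[E_i\xi]_{u_i}\le[\xi]_{u_i}\le q_l(\xi)$. As the
$u_i$ are disjointly supported, $b_l\le\sqrt{m_l}\,q_l$.

Let $\theta_l=c_l\Theta$, where $\Theta$ is given by (\ref{Theta}) for
$q_l$, $b_l$ and~$\nu_l$. Lemma~\ref{interp} with $M=\sqrt{m_l}$ gives
\begin{equation}\label{theta}
\frac{b_l}{4\sqrt{m_l}}\le\theta_l\le\frac{q_l}4
\qquad\text{and}\qquad\theta_l\le c_l\max\{q_l,b_l\}.
\end{equation}
Restrictions to intervals are contractive for $q_l$ and $b_l$, hence
for~$\theta_l$. Therefore
$$\Gamma(s)_l(x)=\bigl(\abs{x(l)}^2+\theta_l(\hat x)^2\bigr)^{1/2}$$
defines a scale.

\begin{lemma}
There is a scale $s$ with $\Gamma(s)=s$.
\end{lemma}

\begin{proof}
The map $\Gamma$ preserves the pointwise order. Consider the scales $s'$
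with $s'\le\Gamma(s')$; the zero scale is one of them. By (\ref{theta})
they satisfy $s'_l(x)^2\le\abs{x(l)}^2+\sum_{h>l}s'_h(x)^2$. Downward
induction from $\max\supp x$ gives
$\sum_ls'_l(x)^2\le\sum_l2^l\abs{x(l)}^2$. So their pointwise supremum
$s$ is a scale. By monotonicity, $s\le\Gamma(s)$. Then
$\Gamma(s)\le\Gamma(\Gamma(s))$, and the definition of $s$ yields
$\Gamma(s)\le s$.
\end{proof}

We fix this scale for the rest of the paper. For $x\in c_{00}$ and
$A\subseteq\N$ put
$$\mu_x(l)=s_l(x)^2,\qquad
\norm x_A=\Bigl(\sum_{l\in A}\mu_x(l)\Bigr)^{1/2},\qquad
\norm x=\norm x_{\N}.$$
We regard $\mu_x$ also as a measure on~$\N$. We abbreviate $\norm
x_{(k,\infty)}$ to $\norm x_{>k}$, and we write $[x]_u$, $b_l(x)$ and
$\theta_l(x)$ for the values of these seminorms at~$\hat x$.

Let $X$ be the completion of $(c_{00},\norm\cdot)$. Since $\norm
x\ge\norm x_{\ell_2}$ and $\norm{Ex}\le\norm x$ for intervals $E$, the
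sequence $(e_i)$ is a bimonotone basis of~$X$.

\begin{remark}\label{first}
Suppose that all entries of $\xi\in\cZ$ are supported in $(n,\infty)$.
Of the intervals $E_i$ of an $l$-special sequence with $\min E_i\le n$,
at most one meets $(n,\infty)$. So these intervals contribute at most
$q_l(\xi)$ to the sum defining $b_l(\xi)$. All other intervals have
codes $k_i>n$.
\end{remark}

\section{The space $X$ is a weak Hilbert space}\label{sec:wH}

We first show that the seminorms of high level almost satisfy two
inequalities of~$\ell_2$.

\begin{lemma}\label{tail}
Let $l>k\ge0$ and $x_1,\dots,x_N\in c_{00}$.
\begin{enumerate}
\item\label{tail-mat} If the matrix $(a_{ij})$ is a contraction on
$\ell_2^N$, then
$$\sum_is_l\Bigl(\sum_ja_{ij}x_j\Bigr)^2\le
N^{2\omega_k}\sum_js_l(x_j)^2.$$
\item\label{tail-block} If the $x_j$ are supported in successive
intervals, then
$$s_l\Bigl(\sum_jx_j\Bigr)^2\le N^{2\omega_k}\sum_js_l(x_j)^2.$$
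\end{enumerate}
\end{lemma}

\begin{proof}
We treat both cases at once. In case (\ref{tail-mat}), let
$I_1=\dots=I_N$ be a finite interval. In case (\ref{tail-block}), let
$I_1,\dots,I_N$ be successive finite intervals, and let $(a_{ij})$ have
ones in the first row and zeros elsewhere. In both cases
$\abs{a_{ij}}\le1$. It suffices to prove that
\begin{equation}\label{induct}
\sum_is_l(y_i)^2\le N^{2\omega_{l-1}}\sum_js_l(x_j)^2,
\qquad y_i=\sum_ja_{ij}x_j,
\end{equation}
for all $x_j$ supported in~$I_j$. Both sides vanish for large $l$, and
we proceed by downward induction.

Assume (\ref{induct}) at all levels above $l$, and put
$K=N^{2\omega_l}$, $\nu=\nu_l$ and $\eta=\eta_l$. Let $d$ be the
function in (\ref{Theta}) for $q_l$ and~$b_l$. In computing $d(\hat
x_j,t)$ we need only use those $\zeta_j$ with $b_l(\zeta_j)\le t$ whose
entries are supported in $I_j$, because we may replace $\zeta_j$ by
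$I_j\zeta_j$. For such $\zeta_j$ we have
$b_l(\sum_ja_{ij}\zeta_j)\le Nt$. The induction hypothesis, applied at
each level $h>l$ to the $h$-th entries, gives
$$\sum_iq_l\Bigl(\hat y_i-\sum_ja_{ij}\zeta_j\Bigr)^2
\le K\sum_jq_l(\hat x_j-\zeta_j)^2.$$
Hence $\sum_id(\hat y_i,Nt)^2\le K\sum_jd(\hat x_j,t)^2$. Integration
gives $\sum_i\theta_l(y_i)^{2+\nu}\le
KN^\nu\sum_j\theta_l(x_j)^{2+\nu}$. By H\"older's inequality,
$$\sum_i\theta_l(y_i)^2\le
N^\eta\Bigl(KN^\nu\sum_j\theta_l(x_j)^{2+\nu}\Bigr)^{1-\eta}
\le KN^{2\nu}\sum_j\theta_l(x_j)^2.$$
In both cases $\sum_i\abs{y_i(l)}^2\le\sum_j\abs{x_j(l)}^2$. Adding the
last two inequalities proves (\ref{induct}).
\end{proof}

Next we deal with the low levels. Let $x\in c_{00}$, $\norm x\le1$, and
$\beta>0$. For a probability vector $u$ put
$$D(u)=\{h: u(h)>\beta^2\mu_x(h)\}.$$
For every $A\subseteq\N$ and all probability vectors $u,u'$ we have
\begin{gather}
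\sum_{h\notin A}\sqrt{u(h)}\,s_h(x)\le
\beta+\mu_x(D(u)\setminus A)^{1/2},\label{D1}\\
\mu_x(D(u)\cap D(u'))\le\beta^{-2}\norm{u\wedge u'}_1.\label{D2}
\end{gather}
For (\ref{D1}), use the definition of $D(u)$ outside $D(u)$, and the
Cauchy--Schwarz inequality on $D(u)\setminus A$. We will also use the
elementary inequality
\begin{equation}\label{union}
\sum_i\mu_x(A_i)\le1+\sum_{i<j}\mu_x(A_i\cap A_j).
\end{equation}

\begin{lemma}\label{head}
If $x\in c_{00}$ is supported in $(n,\infty)$, then
$\norm x^2\le\frac43\norm x_{>n}^2$.
\end{lemma}

\begin{proof}
We may assume that $n\ge1$ and $\norm x=1$. Put $\beta=1/m_n$. For $l\le
n$ let $\cW_l$ be the union of the sets $\cU_k$ over all codes $k>n$ of
level~$l$. Build a set $A_l$ as follows. Start with the empty set and,
as long as some $u\in\cW_l$ has $\mu_x(D(u)\setminus A_l)>\beta^2$,
adjoin $D(u)$ to~$A_l$. This stops after at most $\beta^{-2}$ steps.
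Different levels have different codes, so (\ref{disjoint}) and
(\ref{D2}) give $\mu_x(A_l\cap A_{l'})\le\beta^{-6}\eps_n=n^{-2}$ for
$l\ne l'$. By (\ref{union}),
$$\sum_{l\le n}\mu_x(A_l)\le2.$$

Fix $l\le n$ and write $\hat x=\xi'+\xi''$, where $\xi'_h=\hat x_h$ for
$h\in A_l$ and $\xi'_h=0$ otherwise. By (\ref{D1}), $[\xi'']_u\le2\beta$
for all $u\in\cW_l$. Remark~\ref{first} now gives
$b_l(\xi'')\le1+2\beta m_l\le3$. Since $x(l)=0$, it follows from
(\ref{theta}) that
$$s_l(x)\le\theta_l(\xi')+\theta_l(\xi'')
\le\tfrac14\mu_x(A_l)^{1/2}+3c_l.$$
Thus $\norm x_{[1,n]}\le\frac{\sqrt2}4+3\tau<\frac12$, and so
$\norm x_{>n}^2\ge\frac34$.
\end{proof}

\begin{theorem}\label{wH}
The space $X$ is superreflexive and has property (\ref{main-wH}) of
Theorem~\ref{main}.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{tail}(\ref{tail-mat}) with $k=0$ and $N=2$, and sum
over~$l$. By (\ref{param}),
$$\norm{x+y}^2+\norm{x-y}^2\le2(1+\tau)(\norm x^2+\norm y^2).$$
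So every space finitely representable in $X$ is uniformly non-square,
and hence reflexive by James's theorem \cite{James}. That is, $X$ is
superreflexive.

Lemmas~\ref{tail} and~\ref{head} show that
\begin{equation}\label{matrix}
\sum_i\Bignorm{\sum_ja_{ij}x_j}^2\le
\tfrac43N^{2\omega_k}\sum_j\norm{x_j}^2
\end{equation}
for all $k\ge0$, all $x_1,\dots,x_N\in[e_i]_{i>k}$, and all contractions
$(a_{ij})$ on~$\ell_2^N$.

Let $B=(x_i^*(x_j))_{i,j\le n}$ be as in Theorem~\ref{Pisier}, with
singular values $\alpha_1\ge\dots\ge\alpha_n$. Let $B_k$ be the matrix
obtained by replacing each $x_j$ with $x_j'=(k,\infty)x_j$. For a
contraction $(a_{ij})$, (\ref{matrix}) gives
$$\Bigl|\sum_{i,j}a_{ij}x_i^*(x_j')\Bigr|\le
\sqrt n\Bigl(\sum_i\Bignorm{\sum_ja_{ij}x_j'}^2\Bigr)^{1/2}
\le2n^{1+\omega_k}.$$
Hence the trace norm of $B_k$ is at most $2n^{1+\omega_k}$. Since
$B-B_k$ has rank at most $k$, we get $\alpha_i\le2n^{1+\omega_k}/(i-k)$
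for $i>k$. Take $k=\lfloor i/2\rfloor$. As $\sum_i\omega_{\lfloor
i/2\rfloor}\le1$,
$$\abs{\det B}=\prod_{i=1}^n\alpha_i\le\frac{4^nn^{n+1}}{n!}\le(8e)^n.$$
Therefore $X$ is a weak Hilbert space.

Finally, let $F\subseteq[e_i]_{i>n}$ have dimension at most $\Phi(n)$,
and let $(x_j)$ and $(y_i)$ be as in Theorem~\ref{criterion}. The
Hermitian forms on $F^*$ make up a real vector space of dimension at
most $\Phi(n)^2$. By Carath\'eodory's theorem for cones, we can replace
$(x_j)$ with a family of $N=\Phi(n)^2+1$ vectors without changing either
the form $\sum_j\abs{x^*(x_j)}^2$ or the number $\sum_j\norm{x_j}^2$. Do
the same for $(y_i)$. The map $(x^*(x_j))_j\mapsto(x^*(y_i))_i$ extends
to a contraction $(a_{ij})$ on $\ell_2^N$, and $y_i=\sum_ja_{ij}x_j$.
Since $N\le R_n$, (\ref{matrix}) holds for $k=n$ with the constant
$\frac43(1+\tau)<4$. So $F$ is $2$-isomorphic to a Hilbert space.
\end{proof}

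\section{Orthogonal sequences of vectors and functionals}\label{sec:pairs}

The aim of this section is the following statement.

\begin{theorem}\label{pairs}
Let $(x_n)$ and $(g_n)$ be weakly null sequences in $X$ and $X^*$ with
$g_n(x_n)\to0$. For every $\eps>0$ there is a finitely supported real
sequence $(a_n)$ such that $\sum a_n^2=1$ and
$$\Bignorm{\sum a_nx_n}\cdot\Bignorm{\sum a_ng_n}<\eps.$$
\end{theorem}

We begin with two lemmas which show that averages of suitable lengths
hardly increase the norm.

\begin{lemma}\label{few}
For every $\beta>0$ there is $C$ such that, for each $x\in c_{00}$ with
$\norm x\le1$, at most $C$ integers $k$ satisfy
$\sup_{u\in\cU_k}[x]_u>2\beta$.
\end{lemma}

\begin{proof}
Choose an integer $r>2\beta^{-2}$, and then $n$ with
$r^2\beta^{-2}\eps_n\le1$. If $[x]_u>2\beta$, then
$\mu_x(D(u))>\beta^2$ by (\ref{D1}). If this happened in $r$ different
sets $\cU_k$ with $k\ge n$, then (\ref{disjoint}), (\ref{D2}) and
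(\ref{union}) would give $r\beta^2\le2$. So we can take $C=n+r$.
\end{proof}

\begin{lemma}\label{average}
Let $k\in\N$, and let $(x_n)$ be supported in successive non-empty
finite intervals $J_n$, with $\norm{x_n}\le A$. There is an infinite set
$M\subseteq\N$ with the following property. If $F\subseteq M$ has $N$
elements, $N_k\le N\le R_k$, and $x=N^{-1/2}\sum_{n\in F}x_n$, then
$\norm x\le(1+\tau)A$ and
$$\mu_x(l)\le\frac{1+\tau}N\sum_{n\in F}\mu_{x_n}(l)+16A^2c_l^2
\qquad(l\in\N).$$
\end{lemma}

\begin{proof}
Assume that $A=1$. Let $P_n$ be the set of starts of the codes $k'$ with
$\sup_{u\in\cU_{k'}}[x_n]_u>1/R_k$. By Lemma~\ref{few}, these sets have
uniformly bounded cardinality. So, along a subsequence, their indicator
functions converge pointwise to the indicator function of a finite set.
Passing to a further subsequence which begins beyond that finite set,
and relabeling, we can arrange that $\min J_1>k$ and
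\begin{equation}\label{starts}
P_n\cap[\min J_1,\max J_{n-1}]=\emptyset\qquad(n>1).
\end{equation}
This subsequence gives~$M$. Let $x$ be as in the statement. For $l>k$,
the estimate for $\mu_x(l)$ holds without the last term, by
Lemma~\ref{tail}(\ref{tail-block}) and (\ref{param}).

Let $l\le k$, and let $(E_i,z_i,u_i)$ be $l$-special. By
Remark~\ref{first}, the intervals with $\min E_i<\min J_1$ contribute at
most $\norm x$ to the sum defining $b_l(x)$. Consider any other~$E_i$.
If it meets $J_n$ and also an earlier $J_{n'}$, then $\min E_i\notin
P_n$ by (\ref{starts}), so $[x_n]_{u_i}\le1/R_k$. This applies to all
the $J_n$ that $E_i$ meets, except the first. Hence
$$[E_ix]_{u_i}\le N^{-1/2}(1+N/R_k)\le2N^{-1/2}.$$
Since $m_l\le m_k\le\sqrt N$, we obtain $b_l(x)\le\norm x+2$. Also
$x(l)=0$, so (\ref{theta}) gives $s_l(x)\le c_l(\norm x+2)$.

It follows that $\norm x\le\tau(\norm x+2)+\sqrt{1+\tau}$, and thus
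$\norm x\le2$. Consequently $s_l(x)\le4c_l$ for $l\le k$, which
completes the estimate for~$\mu_x$. Summing it, we get
$\norm x^2\le1+\tau+16\tau^2\le(1+\tau)^2$.
\end{proof}

An \term{orthogonal system} is an infinite sequence $(I_n,x_n,g_n)$ in
which the $I_n$ are successive non-empty finite intervals, $x_n$ and
$g_n$ are supported in $I_n$, the vector $x_n$ is algebraic, and
$$g_n(x_n)=0,\qquad\norm{x_n}\le1,\qquad
\abs{g_n(y)}\le\norm y_{I_n}\quad(y\in c_{00}).$$
A \term{coefficient vector} is a real algebraic $a\in c_{00}$ with $\sum
a_n^2=1$. We write $x(a)=\sum a_nx_n$ and $g(a)=\sum a_ng_n$. Note that
$x(a)$ is algebraic and $g(a)(x(a))=0$.

\begin{proposition}\label{step}
For every orthogonal system there are a coefficient vector $a$ and a
finite interval $I$, with $\min I=\min I_1$ and $I_n\subseteq I$ for
$n\in\supp a$, such that
$$\norm{x(a)}\le1.01\qquad\text{and}\qquad
1.015\,\abs{g(a)(y)}\le\norm y_I\quad(y\in c_{00}).$$
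\end{proposition}

\begin{proof}
Put $j=\min I_1$ and $m=m_j$. These numbers stay fixed when we pass to
subsequences.

\emph{Step 1: probability vectors for the system.}
Pass to a subsequence along which $\mu_{x_n}$ converges pointwise to
some $\mu\in\ell_1$, and does so fast enough that the restriction of
$\abs{\mu_{x_n}-\mu}$ to $[1,\max I_{n-1}]$ has $\ell_1$-norm at most
$2^{-n}$ for $n>1$. Let $\rho\in\ell_1$ be the sum of $\mu$ and all
these restrictions. Put $J_1=[1,\max I_1]$ and $J_n=(\max I_{n-1},\max
I_n]$. As $\mu_{x_n}$ vanishes beyond $J_n$, we have
$\mu_{x_n}\le J_n\mu_{x_n}+\rho$.

Embed $c_{00}$ diagonally into the $\ell_2$-sum of the seminormed spaces
$(c_{00},s_l)$, $l\in I_n$, and extend $g_n$ by the Hahn--Banach
theorem. This gives $w_n\ge0$ supported in $I_n$, with
$\sum_lw_n(l)^2\le1$ and $\abs{g_n(y)}\le\sum_lw_n(l)s_l(y)$. Choose a
probability vector $u_n$ supported in $J_n$ with $2u_n\ge
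w_n^2+J_n\mu_{x_n}$. For a coefficient vector $a$ put $u(a)=\sum
a_n^2u_n$. Then
\begin{equation}\label{dominate}
\mu_{x_n}\le2u_n+\rho\qquad\text{and}\qquad
\abs{g(a)(y)}\le\sqrt2\,[y]_{u(a)}.
\end{equation}

\emph{Step 2: vectors with a prescribed code.}
Put $\rho'(l)=2\rho(l)+40c_l^2$, so that $\rho'\in\ell_1$. We claim that
for all $k,L\in\N$ there is a coefficient vector $a$ such that
$J_n\subseteq(L,\infty)$ for $n\in\supp a$, and
\begin{equation}\label{exact}
u(a)\in\cU_k,\qquad\norm{x(a)}\le(1+\tau)^2,\qquad
\mu_{x(a)}\le3u(a)+\rho'.
\end{equation}
For $h=1,2,\dots$, apply Lemma~\ref{average}, with $h$ in place of $k$,
to a tail of $(x_n)$. Then apply Proposition~\ref{sets}(\ref{sets-V}) to
$R_h$ of the vectors $u_n$, $n\in M$. We obtain successive coefficient
vectors $a^h$, each constant on its support, such that
$u(a^h)\in\cV(N_h)$, $\norm{x(a^h)}\le1+\tau$, and
$$\mu_{x(a^h)}(l)\le(1+\tau)\bigl(2u(a^h)(l)+\rho(l)\bigr)+16c_l^2.$$
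Now apply Lemma~\ref{average}, with the given $k$, to a tail of the
sequence $(x(a^h))_h$. By Proposition~\ref{sets}(\ref{sets-U}), the
resulting set $M$ has a subset $F$ with $N_k$ elements for which
$a=N_k^{-1/2}\sum_{h\in F}a^h$ satisfies $u(a)\in\cU_k$. The lemma gives
the other two conditions in (\ref{exact}).

\emph{Step 3: a special sequence.}
Choose $L\ge j$ so that
$$\sqrt{6\eps_L}+\Bigl(\sum_{l>L}\rho'(l)\Bigr)^{1/2}\le m^{-2}.$$
We construct coefficient vectors $a^{(1)},\dots,a^{(m)}$ and adjacent
intervals $E_1,\dots,E_m$ with $\min E_1=L+1$. Write $x^i=x(a^{(i)})$,
$g^i=g(a^{(i)})$ and $u^i=u(a^{(i)})$. At the $i$-th stage, $\min E_i$
and the code
$$k_i=\sigma(j,E_1,x^1,\dots,E_{i-1},x^{i-1},\min E_i)>L$$
are already determined. By Step~2, take $a^{(i)}$ satisfying
(\ref{exact}) for $k=k_i$, with all $J_n$, $n\in\supp a^{(i)}$, lying
beyond $\min E_i$. Then take $E_i$ long enough to contain these~$J_n$.
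The sequence $(E_i,x^i,u^i)_{i=1}^m$ is $j$-special. Put
$$a=m^{-1/2}\sum_ia^{(i)},\qquad x=x(a),\qquad g=g(a),\qquad
I=[j,\max E_m].$$

\emph{Step 4: the estimate for $g$.}
For every $y\in c_{00}$ and every scalar $\lambda$, (\ref{dominate})
gives
$$\abs{g^i(y)}=\abs{g^i(E_iy-\lambda x^i)}\le
\sqrt2\,[E_iy-\lambda x^i]_{u^i}.$$
Hence $\abs{g(y)}\le\sqrt{2/m}\,b_j(y)\le4\sqrt2\,s_j(y)$, by
(\ref{theta}). On the other hand, the intervals $I_n$, $n\in\supp a$,
are disjoint subsets of $I\setminus\{j\}$. So
$\abs{g(y)}\le\norm y_{I\setminus\{j\}}$, by the Cauchy--Schwarz
inequality. Together these give
$$\norm y_I^2\ge\tfrac{33}{32}\abs{g(y)}^2\ge1.015^2\abs{g(y)}^2.$$

\emph{Step 5: the estimate for $x$.}
Since $m\le R_j$, Lemma~\ref{tail}(\ref{tail-block}), (\ref{param}) and
(\ref{exact}) give $\norm x_{>j}\le(1+\tau)^3$. We claim that
\begin{equation}\label{bl}
b_l(x)\le4\norm x+1\qquad(l\le j).
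\end{equation}
Let $E$ be an interval, and let $(E_i',z_i',u_i')$ be an $l$-special
sequence with codes~$k_i'$. It has at most $m$ terms. We split the sum
defining $b_l(x)$ into three parts.

The indices with $\min E_i'\le L$ contribute at most $\norm x$, by
Remark~\ref{first}.

Suppose that $\min E_i'>L$ and $k_i'\notin\{k_1,\dots,k_m\}$. For any
two probability vectors, $\sum\sqrt{uu'}\le(2\norm{u\wedge
u'}_1)^{1/2}$. So (\ref{disjoint}), (\ref{exact}) and the choice of $L$
give $[x^h]_{u_i'}\le m^{-2}$ for every $h\le m$. Thus
$[x]_{u_i'}\le1/m$, and all these indices together contribute at
most~$1$.

The remaining indices have $k_i'\in\{k_1,\dots,k_m\}$. If there are any,
let $i_0$ be the largest. Since $\sigma$ is injective,
$k'_{i_0}=k_{i_0}$ and $(E_i',z_i')=(E_i,x^i)$ for all $i<i_0$. For such
$i$ we have $E_i'x=m^{-1/2}z_i'$. So the $i$-th summand is zero if $E$
contains $E_i'$ or misses it. This leaves at most two indices below
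$i_0$, and $i_0$ itself. They contribute at most $3\norm x$, and
(\ref{bl}) follows.

Since $x(l)=0$ for $l\le j$, (\ref{theta}) and (\ref{bl}) give
$\norm x\le\tau(4\norm x+1)+(1+\tau)^3$. With $\tau=10^{-3}$, this
implies $\norm x\le1.01$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairs}]
Consider first an orthogonal system. Apply Proposition~\ref{step} to it,
then to the tail which lies beyond the interval obtained, and so on. We
get successive intervals $I_i'$ and successive coefficient vectors $a^i$
such that
$$\bigl(I_i',\ x(a^i)/1.01,\ 1.015\,g(a^i)\bigr)_{i\ge1}$$
is again an orthogonal system. Repeating this $r$ times, we find a
coefficient vector $a$ for the original system with
\begin{equation}\label{iterate}
\norm{x(a)}\le1.01^r\qquad\text{and}\qquad\norm{g(a)}\le1.015^{-r}.
\end{equation}

Now let $(x_n)$ and $(g_n)$ be as in the theorem. We may assume that
$\norm{x_n}\le\frac12$ and $\norm{g_n}\le\frac14$. We may also assume
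that $\inf\norm{x_n}>0$, since otherwise a single term will do. Fix $r$
with $4(1.01/1.015)^r<\eps$.

The basis is shrinking, because $X$ is reflexive. So, after passing to
a subsequence, there are successive finite intervals $I_n$, algebraic
vectors $x_n'$ and functionals $g_n'$, both supported in $I_n$, such
that $\norm{x_n-x_n'}\to0$ and $\norm{g_n-g_n'}\to0$. Choose a bounded
sequence of functionals $h_n$, supported in $I_n$, with $h_n(x_n')=1$.
Replacing $g_n'$ by $g_n'-g_n'(x_n')h_n$, we may assume that
$g_n'(x_n')=0$. Pass to a further subsequence so that
$$\sum_n\bigl(\norm{x_n-x_n'}+\norm{g_n-g_n'}\bigr)
\le\tfrac14\,1.015^{-r}.$$
Then $\norm{x_n'}\le1$ and $\norm{g_n'}\le\frac12$. By Lemma~\ref{head},
$$\abs{g_n'(y)}\le\tfrac12\norm{I_ny}\le\norm{I_ny}_{I_n}
\le\norm y_{I_n}.$$
So $(I_n,x_n',g_n')$ is an orthogonal system. For the coefficient vector
in (\ref{iterate}) we obtain $\norm{\sum a_nx_n}\le2\cdot1.01^r$ and
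$\norm{\sum a_ng_n}\le2\cdot1.015^{-r}$, as required.
\end{proof}

\section{Operators from subspaces to quotients}\label{sec:op}

We can now finish the proofs of the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{wH}, only (\ref{main-op}) remains. Let $T\colon Y\to
X/W$ be an operator, and identify $(X/W)^*$ with $W^\perp\subseteq X^*$.
Let $V$ be the set of pairs of scalars $(\alpha,\beta)$ for which there
are weakly null sequences $(x_n)$ in $Y$ and $(g_n)$ in $W^\perp$ with
$$g_n(x_n)\to\alpha\qquad\text{and}\qquad g_n(Tx_n)\to\beta.$$

The set $V$ is a linear space. It is clearly stable under scalar
multiples. Given two pairs of sequences $(x_n,g_n)$ and $(x_n',g_n')$,
pass to a subsequence of the second so that $g_n(x_n')$, $g_n(Tx_n')$,
$g_n'(x_n)$ and $g_n'(Tx_n)$ all tend to zero. Then
$(x_n+x_n',g_n+g_n')$ produces the sum of the two points of~$V$.

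Next, $(0,1)\notin V$. Otherwise we could pass to a subsequence with
$\abs{g_n(Tx_n)-1}\le\frac14$ for all $n$ and $\sum_{k\ne
n}\abs{g_k(Tx_n)}\le\frac14$. For every finitely supported real $(a_n)$
with $\sum a_n^2=1$ we would then have
$$\frac12\le\Bigl|\sum_{k,n}a_ka_ng_k(Tx_n)\Bigr|\le
\norm T\,\Bignorm{\sum a_nx_n}\,\Bignorm{\sum a_ng_n},$$
contrary to Theorem~\ref{pairs}. Hence there is a scalar $\lambda$ such
that $\beta=\lambda\alpha$ for all $(\alpha,\beta)\in V$.

Suppose that $K=T-\lambda Q_{|Y}$ is not compact. As $Y$ is reflexive,
it contains a weakly null sequence $(x_n)$ with $\norm{Kx_n}=1$. Choose
norm one functionals $h_n\in W^\perp$ with $h_n(Kx_n)=1$. We may assume
that $h_n\to h$ weakly. Then $g_n=h_n-h$ is weakly null and
$g_n(Kx_n)\to1$. Along a subsequence, $(x_n,g_n)$ produces a point of
$V$ with $\beta-\lambda\alpha=1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cor}]
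Write $Z=Y/W$ with $W\subseteq Y\subseteq X$, and let $T\in L(Z)$. By
Theorem~\ref{main}, $(T-\lambda I_Z)Q_{|Y}$ is compact for
some~$\lambda$. Since $Q$ maps $Y$ onto $Z$, the operator $T-\lambda
I_Z$ is compact. So $\iK(Z)$ has codimension one in $L(Z)$.

By Theorem~\ref{Pisier}, $Z$ is a weak Hilbert space and has the
approximation property. Hence $\iK(Z)$ is the closure of the finite rank
operators, and it lies in every non-zero closed ideal. This gives the
list of ideals.

Every infinite-dimensional subspace of $Z$ is itself a subquotient
of~$X$. So every projection on such a subspace is scalar plus compact,
and has a finite-dimensional range or a finite-dimensional kernel. Thus
$Z$ is HI. The span of an unconditional basic sequence is decomposable,
so $Z$ contains no such sequence.
\end{proof}

\begin{remark}
Theorem~\ref{main} also gives a counterpart of $\ell_p\oplus\ell_q$ in
which the formal identity accounts for the whole lattice between the
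compact operators and the two maximal ideals. Let $Y$ be a subspace of
$X$ of infinite dimension and codimension, and let $\iota\colon Y\to X$
be the inclusion. An operator from $X$ to $Y$ is not Fredholm as an
operator on $X$, so it is compact. Hence $L(Y\oplus X)/\iK(Y\oplus X)$
is the algebra of triangular $2\times2$ matrices. As $Y\oplus X$ has the
approximation property, the complete lattice of closed ideals is
$$\xymatrix@R=0pt@C=20pt{
 & & & \mathcal M_1\ar[dr] & \\
\{0\}\ar[r] & \iK\ar[r] & \mathcal J^{\iota}\ar[ur]\ar[dr] & &
L(Y\oplus X).\\
 & & & \mathcal M_2\ar[ur] & }$$
Here $\mathcal J^\iota$ is generated by $\iota$, and $\mathcal M_i$
consists of the operators whose $i$-th diagonal entry is compact. Kania
and Laustsen \cite{KL} obtained this lattice in the same way from a
subspace of the Argyros--Haydon space.
\end{remark}

\begin{question}
Can a space with the properties in Theorem~\ref{main} have type~$2$?
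\end{question}

\begin{question}
Suppose that a weak Hilbert space $Z$ has an unconditional basis, and
that $\iK(Z)$ is the only proper non-trivial closed ideal of $L(Z)$.
Must $Z$ be isomorphic to~$\ell_2$?
\end{question}

\end{document}
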